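\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thr}{Theorem}[section]
\newtheorem{lem}[thr]{Lemma}
\newtheorem{cor}[thr]{Corollary}
\newtheorem{prop}[thr]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fd}{\mathfrak d}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\sig}{\operatorname{sig}}
\newcommand{\rad}{\operatorname{rad}}

\begin{document}

\title[The generic unitary dual]{The generic dual and the generic unitary dual of quasi-split $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Jantzen and Liu classified the generic representations of classical, similitude and general spin groups in terms of supercuspidal data. We treat every quasi-split reductive group over a $p$-adic field, and we determine which generic representations are unitarizable. The answer depends only on a root system built from the rank one reducibility points. The proof does not use types, and there is no condition on $p$ or on the ramification of the group.
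\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Throughout, $F$ is a finite extension of $\mathbb Q_p$, and $G$ is the group of $F$-points of a quasi-split connected reductive group, with a fixed Whittaker datum. In \cite{JL24}, Jantzen and Liu classify the irreducible generic representations of fourteen families of such groups. Their input consists of the generic supercuspidal representations and their rank one reducibility points. The first application they propose is the classification of the generic unitary dual. Starting from the same input, we extend their classification to all $G$ and determine the generic unitary dual of $G$.

The generic unitary dual of the quasi-split classical groups is due to Lapid, Mui\'c and Tadi\'c \cite{LMT04}, and the unitary dual of $G_2$ to Mui\'c \cite{Mui97}. For split groups, the generic unitary representations with Iwahori-fixed vectors were found by Barbasch, Moy and Ciubotaru \cite{BM96,Bar10,Ciu05,BC09}. Those which are also spherical have recently been described uniformly in \cite{Ciu26}. Unitarity can be transferred to a Hecke algebra in other Bernstein components when a suitable type exists \cite{BC13,Ciu18}; see also \cite{AFMO24}. For general $G$, however, the known types reach all components only when $G$ is tame and $p$ is large enough. Solleveld \cite{Sol22} relates every component to graded Hecke algebras without types, and Opdam and Solleveld \cite{OS23} study Hermitian duals in that setting. To our knowledge, the corresponding statement about unitarity has remained open, even for generic representations.

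Our argument has four ingredients:
\begin{itemize}
\item an action of a graded Hecke algebra on a family of induced representations, following Heiermann \cite{Hei11} and Solleveld \cite{Sol22};
\item a Hermitian form on this family with values in the Hecke algebra;
\item Vogan's deformation of signatures \cite{Vog84}, used as by Barbasch and Moy \cite{BM89,BM93}, but on the group and the algebra simultaneously;
\item the trace Paley--Wiener theorem, which lets us cancel certain signs that we cannot compute.
\end{itemize}

To state the results, let $M$ be a Levi subgroup, let $\sigma$ be an irreducible unitary generic supercuspidal representation of $M$, and put $V=\mathfrak a_M^*$. For $\nu\in V$, the representation induced from the twist $\sigma_\nu$ has a unique irreducible generic subquotient $\pi(\sigma,\nu)$. By \cite{Rod73}, this parametrizes the generic dual by the conjugacy classes of triples $(M,\sigma,\nu)$.

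A reduced root $\alpha$ of the split center of $M$ determines a Levi subgroup $M_\alpha$ in which $M$ is maximal. Call $\alpha$ \emph{critical} if Harish-Chandra's $\mu$-function for $M_\alpha$ vanishes at $\sigma$. There is then a unique positive multiple $a_\alpha$ of $\alpha^\vee$ such that, for $\nu\in V$, the representation of $M_\alpha$ induced from $\sigma_\nu$ reduces exactly when $a_\alpha(\nu)=\pm1$. By work of Heiermann and Opdam,
\[
\Phi=\Phi_\sigma=\{a_\alpha:\alpha\text{ critical}\}\subset V^*
\]
is a reduced root system (see \S\ref{prelim}). Let $\fg$ be the complex reductive Lie algebra with Cartan subalgebra $V_\C$ and roots $\Phi$.

Given $\nu$, let $\fg_c$ be the $c$-eigenspace of $\operatorname{ad}\nu$. The connected group with Lie algebra $\fg_0$ has a dense orbit in $\fg_1$. We can choose an $\mathfrak{sl}_2$-triple $(e,h,f)$ with $e$ in this orbit, $h\in V$ and $f\in\fg_{-1}$. Then
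\begin{equation}\label{hz}
\nu=\tfrac12h+z,
\end{equation}
where $z$ lies in the centralizer $\mathfrak z(e)$ of the triple.

The first result is the extension of \cite[Proposition 1.1 and Theorem 1.2]{JL24} to all $G$. Much of its content is implicit in \cite{HO13,Sol22,Sol23}.

\begin{prop}\label{dual}
\ 
\begin{enumerate}
\item $\pi(\sigma,\nu)$ is tempered if and only if $z=0$. It is square-integrable if and only if, in addition, $e$ is distinguished and $\Phi$ has rank $\dim\mathfrak a_M/\mathfrak a_G$.
\item Let $Q$ be a parabolic subgroup with Levi factor $L\supset M$. Let $\tau=\pi^L(\sigma,h/2)$ be a tempered generic representation of $L$, and let $z\in\mathfrak a_L^*$ be strictly positive for $Q$. Put
\[
n_j(c)=\#\{a\in\Phi: a(h)=j,\ a(z)=c\}.
\]
Then $i_Q(\tau_z)$ is irreducible if and only if
\begin{equation}\label{crit}
n_j(1+\tfrac j2)=n_{j+2}(1+\tfrac j2)\quad\text{for all integers }j\ge0.
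\end{equation}
In that case it equals $\pi(\sigma,h/2+z)$, and $h,z$ are as in \eqref{hz}. Every irreducible generic representation arises in this way.
\end{enumerate}
\end{prop}

Let $\HH^0$ be the graded Hecke algebra of $\fg$ with all parameters equal to $1$, and let $X(\nu)$ be its irreducible generic module with central character $\nu$. For a complex reductive Lie algebra $\mathfrak z$, let $\mathcal U_0(\mathfrak z)$ be the set of real parameters at which the principal series of its graded Hecke algebra is irreducible and unitary. This is an explicit finite union of alcoves in the Hermitian locus \cite{BC09,Ciu26}, and it is $\{0\}$ if $\mathfrak z$ is abelian. Our main result is the following.

\begin{thr}\label{main}
For every $G$ and every $(M,\sigma,\nu)$, the following are equivalent:
\begin{enumerate}
\item[(U1)] $\pi(\sigma,\nu)$ is unitarizable;
\item[(U2)] $X(\nu)$ is unitary.
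\end{enumerate}
Suppose that no component of $e$ in a simple factor of $\fg$ lies in one of the eight orbits
\begin{gather*}
A_1+\tilde A_1\text{ in }F_4,\qquad A_2+3A_1\text{ in }E_7,\\
4A_1,\ A_2+2A_1,\ A_3+2A_1,\ D_4(a_1)+A_2,\ A_4+A_2,\ A_4+A_2+A_1\text{ in }E_8.
\end{gather*}
Then these conditions are also equivalent to
\begin{enumerate}
\item[(U3)] $z\in\mathcal U_0(\mathfrak z(e))$.
\end{enumerate}
In a simple factor where one of the eight orbits occurs, the set in \textup{(U3)} is to be replaced by the set tabulated for that orbit in \cite{BC09}.
\end{thr}

The equivalence of (U2) and (U3) is the theorem of Barbasch and Ciubotaru. What is new is the equivalence of (U1) and (U2). It covers all spin, general spin, triality and exceptional groups, with arbitrary supercuspidal support. We deduce it from Theorem \ref{standard}, which applies to every irreducible standard module with supercuspidal support $\sigma_\nu$, generic or not. We do not prove that unitarity is preserved for the Langlands quotients of reducible standard modules.

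The paper is arranged as follows. In \S\ref{prelim} we collect the results that we quote. In \S\ref{hecke} we pass from $G$ to a Hecke algebra, and in \S\ref{forms} we compare Hermitian forms on the two sides. Proposition \ref{dual} and Theorem \ref{main} are proved in \S\ref{generic}. In \S\ref{appl} we specialize to the groups of \cite{JL24} and to principal series.

\section{Notation and preliminaries}\label{prelim}

Fix a maximal split torus $A_0$, a special maximal compact subgroup $K$ in good position with respect to it, and a Weyl-invariant inner product on $\mathfrak a_0^*$. Levi subgroups contain $A_0$, and Weyl group elements are represented in $K$. We write $i_P$ and $r_P$ for normalized induction and Jacquet functors, $\mathcal P(M)$ for the set of parabolic subgroups with Levi factor $M$, and $W(M)=N_G(M)/M$. The unramified character attached to $\lambda\in V_\C$ is $\chi_\lambda$, and $\sigma_\lambda=\sigma\otimes\chi_\lambda$. The Hermitian dual of $\pi$ is $\pi^h$, and $\mathcal R(G)$ is the Grothendieck group of representations of finite length. A superscript $L$ refers to a Levi subgroup $L$ in place of $G$. General references are \cite{Ren10,Wal03}.

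A \emph{standard module} is a representation $i_Q(\tau_z)$, where $\tau$ is an irreducible tempered representation of the Levi factor $L$ of $Q$, and $z\in\mathfrak a_L^*$ is strictly positive for $Q$. We use three standard facts; see \cite[XI.2]{BW00} and \cite[IV]{Wal03}.
\begin{enumerate}
\item[(L1)] The standard modules form a basis of $\mathcal R(G)$. Each has a unique irreducible quotient, of multiplicity one. Every other constituent has Langlands data $(Q',\tau',z')$ with $|z'|<|z|$.
\item[(L2)] The quotient is Hermitian if and only if $(L,\tau,z)$ is conjugate to $(L,\tau,-z)$. The invariant Hermitian forms on $i_Q(\tau_z)$ then come from the quotient, and so form a real line.
\item[(L3)] $i_Q(\tau_{tz})$ is irreducible for all $t>0$ outside a discrete set.
\end{enumerate}
For (L3), note that the composite of the two long intertwining operators is a product of rank one scalars, each a nonzero meromorphic function of $t$.

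An irreducible tempered representation is a summand of some $i_Q\delta$ with $\delta$ square-integrable, and the pair $(L,\delta)$ is unique up to conjugacy. Its \emph{class} is this pair, taken up to conjugacy and up to twists by unitary unramified characters of $L$. The class of a standard module $i_Q(\tau_z)$ is the class for $G$ determined by that of $\tau$. By (L1),
\begin{equation}\label{classes}
\mathcal R(G)=\bigoplus_\fd\mathcal R(G)_\fd,
\end{equation}
where $\mathcal R(G)_\fd$ is spanned by the standard modules of class $\fd$.

We next recall the rank one theory for a fixed pair $(M,\sigma)$. Let $\Sigma(P)$ be the set of reduced roots of $P\in\mathcal P(M)$, and let $J_{P'|P}(\lambda):i_P\sigma_\lambda\to i_{P'}\sigma_\lambda$ be the standard intertwining operator. It is nonzero wherever it is regular \cite[IV.1]{Wal03}. Write $J_\alpha$ for the operator in $M_\alpha$ and $j_\alpha=J_{-\alpha}J_\alpha$. The scalar $j_\alpha=j_{-\alpha}$ is a positive multiple of $\mu_\alpha^{-1}$, and it is positive on $iV$ away from its poles. The following results are due to Harish-Chandra and Silberger; see \cite[\S5.4]{Sil79}, \cite{Sil80} and \cite[\S1]{Hei11}.
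\begin{enumerate}
\item[(R1)] If $\alpha$ is not critical, then $J_\alpha$ and $j_\alpha^{\pm1}$ are holomorphic on a tube around $V$. If moreover a nontrivial $s\in N_{M_\alpha}(M)/M$ fixes $\sigma$, then the operator attached to $s$ on the representation of $M_\alpha$ induced from $\sigma$ is not scalar.
\item[(R2)] If $\alpha$ is critical, then $N_{M_\alpha}(M)/M=\{1,s_\alpha\}$, the reflection $s_\alpha$ fixes $\sigma$, and $\sigma$ induces irreducibly to $M_\alpha$. The functions $a_\alpha J_\alpha$ and $(j_\alpha/(1-a_\alpha^{-2}))^{\pm1}$ are holomorphic on a tube around $V$.
\end{enumerate}
Suitable multiples of the critical roots form a root system. For generic $\sigma$, Heiermann and Opdam show that on each irreducible component the reducibility points are either all equal, or become equal when the component is replaced by its dual. This is the hypothesis of \cite[Theorem 4.1]{HO13}, verified in the proof of Theorem 5.1 there; see also \cite[Theorem 4.7]{Sol23}. In our notation it reads as follows.
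\begin{enumerate}
\item[(R3)] $\Phi$ is a reduced crystallographic root system, with Weyl group $W=\langle s_\alpha\rangle$.
\end{enumerate}
Fix $P\in\mathcal P(M)$, and hence a positive system $\Phi^+$. The stabilizer of $\sigma$ in $W(M)$ is $W_\sigma=W\rtimes R$, where $R$ is the subgroup preserving $\Phi^+$.

Finally, we recall graded Hecke algebras \cite{Lus89}. The algebra $\HH=\HH^0\rtimes R$ is generated by $\C[V]$ and a copy $\{t_w\}$ of $W_\sigma$, with relations
\[
t_s\varphi-s(\varphi)t_s=\frac{\varphi-s(\varphi)}a,\qquad t_r\varphi=r(\varphi)t_r .
\]
Here $s$ is the reflection in a simple root $a$, and $r\in R$. Hermitian forms are taken with respect to the conjugate-linear anti-involution
\begin{equation}\label{star}
t_w^*=t_w^{-1},\qquad x^*=-x+\sum_{a\in\Phi^+}x(a^\vee)\,t_{s_a}\quad(x\in V^*).
\end{equation}
Let $\mathcal D$ be the category of finite-dimensional $\HH$-modules whose $\C[V]$-weights lie in $V$. Such a module is \emph{tempered} if $\lambda\cdot x\le0$ for all weights $\lambda$ and all dominant $x\in V$. We need the following facts.
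\begin{enumerate}
\item[(H1)] If $\lambda\in V_\C$ and $a(\lambda)\ne\pm1$ for all $a\in\Phi$, then $\HH^0\otimes_{\C[V]}\C_\lambda$ is irreducible \cite{KR02}.
\item[(H2)] For $\nu\in V$ antidominant, $X(\nu)$ is the unique irreducible quotient of $\HH^0\otimes_{\C[V]}\C_\nu$. It is tempered if and only if $z=0$. It is then a discrete series module for the semisimple part of $\HH^0$ if and only if $e$ is distinguished. The standard $\HH^0$-module with Langlands data $X^L(h/2)$ and $z$ is irreducible if and only if the nilpotent element attached to $X^L(h/2)$ lies in the dense orbit of $\fg_1$, for $\nu=h/2+z$. These results go back to \cite{KL87,BM94} and are collected in \cite[\S\S1--2]{BC09}.
\item[(H3)] Irreducible tempered $\HH^0$-modules are unitary \cite{BM93}.
\item[(H4)] The restrictions to $W_\sigma$ of the irreducible tempered modules in $\mathcal D$ are linearly independent \cite[Theorem 6.5]{Sol10}. In particular, there are finitely many such modules.
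\end{enumerate}
By Clifford theory, an irreducible $\HH$-module $X$ restricts to a direct sum of $R$-conjugates of one irreducible $\HH^0$-module $X^0$, and it is a summand of $\HH\otimes_{\HH^0}X^0$. Since $R$ commutes with $*$,
\begin{equation}\label{clifford}
X\text{ is unitary}\iff X^0\text{ is unitary}.
\end{equation}
In particular, (H3) also holds for $\HH$.

\section{Hecke algebras}\label{hecke}

Let $\mathcal C$ be the category of representations of $G$ of finite length whose irreducible subquotients have supercuspidal support $(M,\sigma_\lambda)$ with $\lambda\in V$. An equivalence between $\mathcal C$ and a category of graded Hecke algebra modules is due to Solleveld \cite[Theorem B]{Sol22}. We need a version built from unitarily normalized operators, so we give the construction with proofs.

\subsection{Intertwining operators}

Let $\Omega=\{\lambda\in V_\C:|\operatorname{Im}\lambda|<\eta\}$. Take $\eta$ so small that (R1) and (R2) hold on $\Omega$, and that for $\lambda,\lambda'\in\Omega$ and $w\in W(M)$,
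\begin{equation}\label{small}
w(\sigma_\lambda)\cong\sigma_{\lambda'}\ \Longrightarrow\ w\in W_\sigma\text{ and }\lambda'=w\lambda .
\end{equation}
This is possible because $\{\mu:w\sigma\cong\sigma_\mu\}$ is a discrete subset of $iV$. Let $\cO$ and $\mathcal M$ be the rings of holomorphic and meromorphic functions on $\Omega$, and put $\varphi^\dagger(\lambda)=\overline{\varphi(-\bar\lambda)}$.

Write $j_\alpha=u_\alpha^2(1-a_\alpha^{-2})$ if $\alpha$ is critical and $j_\alpha=u_\alpha^2$ otherwise, with $u_\alpha\in\cO^\times$ and $u_\alpha(0)>0$. Put $c_\alpha=u_\alpha(a_\alpha+1)/a_\alpha$ in the first case and $c_\alpha=u_\alpha$ in the second. Then $c_\alpha c_{-\alpha}=j_\alpha$ and $c_\alpha^\dagger=c_{-\alpha}$. As in \cite[\S2]{Art89}, it follows that the operators
\[
N_{P'|P}(\lambda)=J_{P'|P}(\lambda)\prod_{\alpha\in\Sigma(P)\setminus\Sigma(P')}c_\alpha(\lambda)^{-1}
\]
satisfy $N_{P''|P}=N_{P''|P'}N_{P'|P}$ and $N_{P'|P}(\lambda)^*=N_{P|P'}(-\bar\lambda)$. Their poles are at most simple, and lie on the hyperplanes $a_\alpha=-1$ with $\alpha\in\Sigma(P)\setminus\Sigma(P')$ critical.

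Put $I(\lambda)=i_P\sigma_\lambda$, realized on a fixed space $I_K$ of functions on $K$. For $w\in W_\sigma$, compose $N_{w^{-1}Pw|P}(\lambda)$ with left translation by $w$ and with an isomorphism $w\sigma\cong\sigma$. This gives $N(w,\lambda):I(\lambda)\to I(w\lambda)$, well defined up to a constant. We call a choice of constants \emph{admissible} if
\[
N(wv,\lambda)=N(w,v\lambda)N(v,\lambda),\qquad N(w,0)=1\ \text{ for }w\in W.
\]

Such a choice exists. The Whittaker functionals on $I(0)$ form a line, and we can require each $N(w,0)$ to act trivially on it. The first identity holds up to a constant by Schur's lemma, and evaluation at $0$ shows that the constant is $1$. For the second, let $a=a_\alpha$ be a simple root of $\Phi$, with reflection $s$. Some $P'\in\mathcal P(M)$ defines the same $\Phi^+$ and has $\alpha$ as a simple root. Conjugation by $N_{P'|P}$ turns $N(s,\lambda)$ into an operator induced from $M_\alpha$. By (R2), it is a constant scalar on the hyperplane $a=0$. Therefore
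\begin{equation}\label{wall}
N(s,\lambda)=1\quad\text{if }a(\lambda)=0.
\end{equation}

Two admissible choices differ by a character of $R$. For any of them, $N(w,0)$ has finite order and is a multiple of a unitary operator, so it is unitary. Hence
\begin{equation}\label{unitaryN}
N(w,-\bar\lambda)^*N(w,\lambda)=1 .
\end{equation}

Let $I=I_K\otimes\cO$, with $G$ acting on the value at $\lambda$ through $I(\lambda)$. The formula
\[
(fn_w)(\lambda)=N(w^{-1},w\lambda)f(w\lambda)
\]
defines a right action of $\mathcal M\rtimes W_\sigma=\bigoplus_w n_w\mathcal M$ on $I_K\otimes\mathcal M$, commuting with $G$. By \cite[\S5]{Lus89}, $\HH$ embeds in this crossed product by
\begin{equation}\label{ts}
t_s=\frac1a+n_s\,\frac{a-1}a,\qquad t_r=n_r\quad(r\in R).
\end{equation}
The subalgebra $\HH_\cO=\bigoplus_w t_w\cO$ preserves $I$. Indeed, for $f\in I$ the section $fn_s$ has at most a simple pole along $a=1$, and it equals $f$ along $a=0$ by \eqref{wall}. So $ft_s$ is holomorphic.

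\subsection{The equivalence of categories}

Each $X\in\mathcal D$ is an $\HH_\cO$-module by Taylor expansion. Put
\[
\cF X=I\otimes_{\HH_\cO}X.
\]
This lies in $\mathcal C$, being a quotient of $I\otimes_\cO X$. For $\pi$ of finite length, let $\cG\pi$ be the $\HH_\cO$-module of those $G$-maps $I\to\pi$ which depend only on finitely many Taylor coefficients at finitely many points of $\Omega$.

Let $B$ be the ring of regular functions on the torus of unramified characters of $M$. Then $\Pi=i_P(\sigma\otimes B)\subset I$ is Bernstein's finitely generated projective module. By second adjointness, $\cG\pi$ is the sum of the generalized eigenspaces of $B$ in
\[
\Hom_G(\Pi,\pi)=\Hom_M(\sigma\otimes B,r_{\bar P}\pi)
\]
for the characters $\chi_\lambda$ with $\lambda\in\Omega$. Thus $\cG$ is exact, and
\begin{equation}\label{weights}
\dim(\cG\pi)_\lambda=[r_{\bar P}\pi:\sigma_\lambda],
\end{equation}
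where the subscript denotes the generalized weight space.

Call $P'\in\mathcal P(M)$ \emph{adapted} if it defines the positive system $\Phi^+$. Every member of $\mathcal P(M)$ has an adapted $W$-conjugate. For adapted $P'$, the operator $N_{P'|P}$ is holomorphic and invertible on $\Omega$, commutes with the $n_w$, and preserves the pairing between the values at $\lambda$ and $-\bar\lambda$. We may therefore replace $P$ by any adapted $P'$, here and in \S\ref{forms}.

\begin{prop}\label{equiv}
The functors $\cF:\mathcal D\to\mathcal C$ and $\cG:\mathcal C\to\mathcal D$ are inverse equivalences.
\end{prop}

\begin{proof}
We first show that for all $\lambda\in\Omega$ the map
\[
\iota_\lambda:\HH_\cO\otimes_\cO\C_\lambda\to\cG I(\lambda),\qquad t_w\otimes1\mapsto\big(f\mapsto(ft_w)(\lambda)\big),
\]
is bijective. As $\Pi$ is finitely generated and projective, the spaces $\Hom_G(\Pi,I(\lambda))$ form a holomorphic vector bundle on $\Omega$. By the geometric lemma and \eqref{small}, the $\cG I(\lambda)$ form a subbundle of rank $|W_\sigma|$. The determinant of $\iota_\lambda$ is a holomorphic section of a line bundle. So it is enough to prove bijectivity outside a set of codimension two, and there are three cases.

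Suppose that $\lambda$ has trivial stabilizer in $W_\sigma$. Put
\[
m_w=n_w\prod_{a>0,\ wa<0}\frac{a-1}a .
\]
A reduced expression writes $m_w$ as a product of elements $t_s-1/a$ and one $t_r$. Since no root vanishes at $\lambda$, the map $f\mapsto(fm_w)(\lambda)$ lies in the image of $\iota_\lambda$. The product in $m_w$ cancels the normalizing factors up to a unit. Hence this map is evaluation at $w\lambda$ followed by a nonzero multiple of an unnormalized intertwining operator. It is therefore nonzero, of weight $w\lambda$. These weights are distinct, so $\iota_\lambda$ is onto.

In the other two cases the stabilizer is $\{1,s\}$, where $s$ is a reflection. We may assume that $a(\lambda)\ne\pm1$ for all $a\in\Phi$. If $s\in W$, then by (H1) the source of $\iota_\lambda$ restricts to a sum of $|R|$ irreducible $\HH^0$-modules. They have distinct central characters and are permuted transitively by $R$. So the source is irreducible, and the nonzero map $\iota_\lambda$ is injective.

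If $s\notin W$, then $s$ is the nontrivial element of $N_{M_\alpha}(M)/M$ for a root $\alpha$ which is not critical. No $a\in\Phi$ vanishes at $\lambda$, so all the maps $f\mapsto(fn_w)(\lambda)$ lie in the image of $\iota_\lambda$, and they are surjective. Only those for $w$ and $ws$ have the same weight. They differ by $N(s,\lambda)$, which is conjugate to an operator induced from $M_\alpha$ and is not scalar by (R1). So they are independent, and $\iota_\lambda$ is onto.

Now $\cF$ is left adjoint to $\cG$. By exactness, the unit $X\to\cG\cF X$ is bijective for $X=\HH_\cO\otimes_\cO Y$, with $Y$ any finite-dimensional $\C[V]$-module with real weights. Every object of $\mathcal D$ has a presentation by such modules, so the unit is always bijective. An irreducible $\pi\in\mathcal C$ is a quotient of $i_{P'}\sigma_\lambda$ for some adapted $P'$ and some $\lambda\in V$, so $\cG\pi\ne0$. Thus $\cG$ is exact and faithful on $\mathcal C$. It carries the counit to an isomorphism, so the counit is an isomorphism.
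\end{proof}

\subsection{Induction and temperedness}

Call a parabolic subgroup $Q$ with Levi factor $L\supset M$ adapted if it contains an adapted member of $\mathcal P(M)$, which we then take as $P$. The group $W_\sigma^L$ is the stabilizer in $W_\sigma$ of a dominant element of $V$. So $\Phi^L$ is a standard parabolic subsystem, $R^L\subset R$ and $\HH^L\subset\HH$. An admissible choice for $G$ gives one for $L$, and $I=i_Q(I^L)$ as a right $\HH^L_\cO$-module. Writing $\Ind Y=\HH\otimes_{\HH^L}Y$, we obtain
\begin{equation}\label{ind}
\cF(\Ind Y)=i_Q(\cF^LY).
\end{equation}

For $z\in\mathfrak a_L^*$, let $Y_z$ be the twist of $Y$ by the automorphism of $\HH^L_\cO$ which fixes the $t_w$ and sends $\varphi$ to $\varphi(\cdot+z)$. Translation of sections by $z$ identifies $\cF^L(Y_z)$ with $(\cF^LY)_z$. After conjugation, every standard module in $\mathcal C$ therefore has the form
\begin{equation}\label{std}
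i_Q(\tau_z)=\cF(\Ind T_z),\qquad Q\text{ adapted},\quad\tau=\cF^LT .
\end{equation}

\begin{lem}\label{temp}
Let $X\in\mathcal D$ be irreducible and $\pi=\cF X$.
\begin{enumerate}
\item The length of $r_{\bar P}\pi$ is $[W(M):W_\sigma]\dim X$.
\item $\pi$ is tempered if and only if $X$ is tempered.
\item A tempered $\pi$ is square-integrable if and only if $\lambda\cdot x<0$ for all weights $\lambda$ of $X$ and all dominant $x\notin\mathfrak a_G^*$.
\end{enumerate}
\end{lem}

\begin{proof}
The constituents of $r_{\bar P}\pi$ are real twists of the $w\sigma$, with $w\in W(M)/W_\sigma$. Conjugate by $w^{-1}$, and then by an element of $W$. This shows that the number of twists of $w\sigma$ equals the number of twists of $\sigma$ in $r_{\bar P'}\pi$ for an adapted $P'$. By \eqref{weights}, this number is $\dim X$, which proves (1).

In the same way, Casselman's criterion need only be tested on the constituents $\sigma_\lambda$ of $r_{\bar P'}\pi$ with $P'$ adapted. For each such $P'$, these $\lambda$ are the weights of $X$. The closed chambers of the adapted $P'$ cover exactly the dominant chamber of $\Phi$. This gives (2) and (3).
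\end{proof}

\section{Hermitian forms}\label{forms}

In this section we transfer Hermitian forms through $\cF$ and compare their signatures. Forms are linear in the first variable and may be degenerate.

\subsection{Transfer of forms}

Define $\cO$-valued forms on $I$ and on $\HH_\cO$ by
\begin{align*}
(f,g)(\lambda)&=\int_K\langle f(\lambda)(k),\,g(-\bar\lambda)(k)\rangle\,dk,\\
\Big(\sum t_w\varphi_w,\sum t_w\psi_w\Big)&=\sum\varphi_w\psi_w^\dagger .
\end{align*}
Both are Hermitian with respect to $\dagger$, and the first is $G$-invariant. After extension of scalars to $\mathcal M$, both satisfy
\begin{equation}\label{equivariant}
(fn_w,gn_w)=(f,g)\circ w .
\end{equation}
For $I$, this is \eqref{unitaryN}. For $\HH_\cO$ it is clear when $w\in R$. For a simple reflection, \eqref{ts} gives $t_vn_s=(t_{vs}a-t_v)(a-1)^{-1}$. Since $a^\dagger=-a$, we find $(t_vn_s,t_vn_s)=1$ and $(t_vn_s,t_{vs}n_s)=0$, as required.

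For $f,g$ both in $I$, or both in $\HH_\cO$, put
\[
[g,f]=\sum_{w\in W_\sigma}t_w\,(f,gt_w)\in\HH_\cO .
\]
This element is characterized by $([g,f],\xi)=(f,g\xi)$ for all $\xi\in\HH_\cO$.

\begin{lem}\label{bracket}
The map $\xi\mapsto\xi^*=[\xi,1]$ is an anti-involution of $\HH_\cO$ extending \eqref{star}, and
\[
[g,f\xi]=[g,f]\xi,\qquad[g\xi,f]=\xi^*[g,f],\qquad[g,f]^*=[f,g].
\]
\end{lem}

\begin{proof}
The first identity is clear for $\xi\in\mathcal M$. By \eqref{equivariant},
\[
([g,fn_w],\xi n_w)=(fn_w,g\xi n_w)=(f,g\xi)\circ w=([g,f]n_w,\xi n_w).
\]
So it also holds for $n_w$, and hence for all elements. Applied to $\HH_\cO$, it gives $(\xi^*\xi',\xi'')=(\xi',\xi\xi'')$. Thus $*$ is the adjoint for left multiplication, and is an anti-involution. The third identity now follows from $([g,f]\xi,\xi')=(f\xi,g\xi')$, and the second follows from the other two.

Clearly $t_w^*=t_w^{-1}$. For $x\in V^*$ we have the commutation rule
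\[
xt_w=t_w\,w^{-1}(x)+\sum_{a>0,\ w^{-1}a<0}x(a^\vee)\,t_{s_aw}.
\]
The first term defines a skew-adjoint operator. The adjoint of the second is the corresponding sum over $a>0$ with $w^{-1}a>0$. Adding the two gives the formula for $x+x^*$ in \eqref{star}.
\end{proof}

Let $b$ be an invariant sesquilinear pairing between $X,X'\in\mathcal D$. It is invariant under $\HH_\cO$, because polynomials are dense in $\cO$. By Lemma \ref{bracket}, the formula
\begin{equation}\label{transfer}
(\cF b)(f\otimes x,\,g\otimes x')=b([g,f]x,\,x')
\end{equation}
defines a $G$-invariant pairing between $\cF X$ and $\cF X'$. This construction commutes with taking the conjugate transpose of $b$.

Let $Q$ be adapted, and define $[g,f]_L$ by summing only over $W^L_\sigma$. The identities of Lemma \ref{bracket} hold for $[\ ,\ ]_L$ and the involution of $\HH_\cO^L$, with the same proof. So an invariant pairing $b$ of $\HH^L$-modules induces the invariant pairing
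\[
(\Ind b)(\xi\otimes y,\,\xi'\otimes y')=b([\xi',\xi]_L\,y,\,y').
\]
This is the induced form of \cite{BM96}. It is an orthogonal sum of copies of $b$, indexed by $W_\sigma/W^L_\sigma$.

\begin{prop}\label{duality}
\ 
\begin{enumerate}
\item Under \eqref{ind}, $\cF(\Ind b)$ is obtained by integrating $\cF^Lb$ over $K$.
\item Formula \eqref{transfer} gives a natural isomorphism $\cF(X^h)\cong(\cF X)^h$.
\end{enumerate}
Consequently, $b\mapsto\cF b$ is a bijection between the invariant Hermitian forms on $X$ and those on $\cF X$. It respects radicals and orthogonal complements of submodules.
\end{prop}

\begin{proof}
For $f,g\in I=i_Q(I^L)$, the definitions give
\[
[1,[g,f]]_L=[g,f]_L=\int_K[g(k),f(k)]^L\,dk,
\]
where the last bracket is the one on $I^L$. This proves (1).

By (1) for $L=M$, the natural map $\cF(X^h)\to(\cF X)^h$ is bijective when $X$ is induced from $\C[V]$. Both sides are exact in $X$, and every $X$ has a presentation by such modules. This proves (2). For the last assertion, view a form on $X$ as a map $X\to X^h$, and the orthogonal complement of $Z\subset X$ as the kernel of $X\to Z^h$.
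\end{proof}

\subsection{Signs of tempered representations}

Let $T\in\mathcal D$ be irreducible and tempered. By (H3), it has a positive definite invariant form $b_T$. The representation $\pi=\cF T$ is irreducible and tempered, so $\cF b_T$ is definite. Let $\epsilon(\pi)=\pm1$ be its sign. We do not know whether it is always $1$, but the following lemma will be enough.

\begin{lem}\label{sign}
The sign $\epsilon(\pi)$ depends only on the class of $\pi$.
\end{lem}

\begin{proof}
We first check that $\epsilon$ is determined by $(G,K,M,\sigma)$. It does not depend on $\eta$, on the inner product of $\sigma$, or on the adapted subgroup $P$. A change of admissible constants multiplies the $t_w$ by scalars of modulus one. This changes neither the algebra $\HH_\cO$ of operators on $I$, nor its involution, nor the form $[\ ,\ ]$. Finally, conjugation by a representative of $w\in W$ transports the construction for $\Phi^+$ to that for $w\Phi^+$, and fixes $\pi$. The same remarks apply to $\epsilon^L$ for any $L\supset M$.

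Write $\pi\subset i_Q\delta$, with $Q$ adapted and $\delta=\cF^LD$ square-integrable. The form $\Ind b_D$ is positive. By Proposition \ref{duality}(1), its transfer is definite of sign $\epsilon^L(\delta)$. Restricting to $T\subset\Ind D$, we get $\epsilon(\pi)=\epsilon^L(\delta)$.

Suppose that $\pi'\in\mathcal C$ is in the same class, with data $(L',\delta')$ chosen in the same way. Then $gLg^{-1}=L'$ and $g\delta\cong\delta'\otimes\chi$ for some $g\in G$ and some unitary unramified character $\chi$ of $L'$. Compare supercuspidal supports. After modifying $g$ by an element of $L'$, we may assume that $g\in K\cap N_G(M)$ and $g\sigma\cong\sigma\otimes\chi$. Conjugation by $g$, followed by twisting by $\chi^{-1}$, carries $(L,M,\sigma,\delta)$ to $(L',M,\sigma,\delta')$. Since $\chi$ is a unitary character of the whole group $L'$, the twist does not affect the intertwining operators, the functions $j_\alpha$ or the pairings for $L'$. Hence $\epsilon^L(\delta)=\epsilon^{L'}(\delta')$.
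\end{proof}

\subsection{Signatures}

The signature of a Hermitian form on a finite-dimensional space is the number of positive eigenvalues minus the number of negative ones. Let $b$ be an invariant Hermitian form on $Y\in\mathcal D$. Its \emph{joint signature} $\mathbf s(b)$ is the following family of integers:
\begin{itemize}
\item the signatures of $b$ on the $W_\sigma$-isotypic components of $Y$;
\item the signatures of $\cF b$ on the $C$-isotypic components of $\cF Y$, for all compact open subgroups $C\subset G$.
\end{itemize}

The joint signature is additive in orthogonal sums. By Proposition \ref{duality}, it is unchanged if we divide by the radical, or pass to $Z^\perp/Z$ for an isotropic submodule $Z$. An irreducible submodule is either isotropic or an orthogonal summand. By induction on the length,
\begin{equation}\label{devissage}
\mathbf s(b)=\sum_i\mathbf s(b_i),
\end{equation}
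where the $b_i$ are nondegenerate forms on some of the composition factors of $Y/\rad b$. The remaining factors occur in pairs $\{X,X^h\}$.

We use the following form of the Jantzen filtration argument, because it passes easily through $\cF$.

\begin{lem}\label{jump}
Let $A(u)$ be a Hermitian matrix of size $l$, analytic in a real variable $u$ near $0$. Let $b^{(m)}$ be the Hermitian form on $(\C[u]/u^m)^l$ given by the coefficient of $u^{m-1}$ in ${}^t\bar y(u)A(u)x(u)$. Suppose that $n>0$ is even and that $u^n\rad b^{(m)}=0$ for all $m$. Then for small $u>0$,
\[
\sig A(\pm u)=\sig b^{(n+1)}\pm\sig b^{(n)} .
\]
\end{lem}

\begin{proof}
After an analytic change of basis, $A$ is diagonal, with entries $0$ or $cu^k$, where $c=\pm1$. The hypothesis excludes $0$ and gives $k\le n$. For the entry $cu^k$ and $m\ge k$, the nondegenerate part of $b^{(m)}$ is antidiagonal of size $m-k$. Its signature is $c$ if $m-k$ is odd, and $0$ otherwise. Both sides of the formula therefore equal $c(\pm1)^k$.
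\end{proof}

\begin{prop}\label{vogan}
Let $b$ be an invariant Hermitian form on an irreducible $X\in\mathcal D$. There are integers $m_T$, indexed by the irreducible tempered $T\in\mathcal D$, such that
\[
\mathbf s(b)=\sum_Tm_T\,\mathbf s(b_T).
\]
\end{prop}

\begin{proof}
Let $\Lambda$ be the group generated by the $\mathbf s(b_T)$. We may assume that $b\neq0$ and that $X$ is not tempered. Write the standard module of $\cF X$ as in \eqref{std}, and let $\sigma_{\nu_\tau}$ be the supercuspidal support of $\tau$. By (H4) for the Levi subgroups containing $M$, the number $|\nu_\tau|$ takes finitely many values. We use descending induction on it.

Put $Y_t=\Ind T_{tz}$. This is a polynomial family of modules on a fixed representation of $W_\sigma$. For $t>0$, let $X_t$ be its irreducible quotient, which is Hermitian by (L2). Any other constituent of $Y_t$ has Langlands data satisfying
\[
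|\nu_{\tau'}|^2+|z'|^2=|\nu_\tau|^2+|tz|^2,\qquad|z'|<|tz|.
\]
So the induction hypothesis applies to it. All constituents of $Y_0$ are tempered.

Invariance of a Hermitian form on $Y_t$ is a system of real linear equations, polynomial in $t$. By (L2), its solutions form a line for each $t>0$. Choose a polynomial solution $\beta_t$ whose coordinates have no common factor. For every $t>0$ it is then a nonzero form coming from $X_t$. By (L3), $\det\beta_t$ has finitely many zeros.

The forms $\cF\beta_t$ are also analytic in $t$. To see this, let $f\in I_K$ be a constant section and $y\in T$. The element $f\otimes(1\otimes y)$ of $\cF Y_t=i_Q(\tau_{tz})$ is independent of $t$ in the compact realization, and such elements span. By \eqref{transfer}, their pairings are the analytic functions $\beta_t([g,f](1\otimes y),1\otimes y')$. For each compact open subgroup, an isotypic component of $\cF Y_t$ is the image of an analytic family of projections of finite rank, so it has analytic local bases. By Proposition \ref{duality}, $\cF\beta_t$ is nondegenerate whenever $\beta_t$ is. Hence $\mathbf s(\beta_t)$ is constant between consecutive zeros of $\det\beta_t$.

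Fix $t_0\in[0,1]$ and put $u=t-t_0$. Reducing the family modulo $u^m$ gives a module $Y^{(m)}\in\mathcal D$. It carries an invariant form $\beta^{(m)}$, defined as in Lemma \ref{jump}. By \eqref{ind} and \eqref{transfer}, $(\cF Y^{(m)},\cF\beta^{(m)})$ is obtained from $(\cF Y_t,\cF\beta_t)$ in the same way. Since $\det\beta_t$ is not identically zero, there is an even $n>0$ with $u^n\rad\beta^{(m)}=0$ for all $m$. By Proposition \ref{duality}, the same $n$ works for $\cF\beta^{(m)}$. Applying Lemma \ref{jump} to every isotypic component, we get, for small $u>0$,
\begin{equation}\label{cross}
\mathbf s(\beta_{t_0\pm u})=\mathbf s(\beta^{(n+1)})\pm\mathbf s(\beta^{(n)}).
\end{equation}
For $t_0=0$, both terms on the right lie in $\Lambda$ by \eqref{devissage}.

Let $t_0>0$. The module $Y^{(m)}$ contains $X_{t_0}$ exactly $m$ times. On each graded piece for the powers of $u$, the map $Y^{(m)}\to(Y^{(m)})^h$ is $\beta_{t_0}$. So its kernel $\rad\beta^{(m)}$ does not contain $X_{t_0}$. The submodule $Z=u^{\lceil m/2\rceil}Y^{(m)}$ is isotropic and contains $X_{t_0}$ exactly $\lfloor m/2\rfloor$ times. The same is then true of $Y^{(m)}/Z^\perp$. Hence $Z^\perp/Z$ contains $X_{t_0}$ once, outside the radical, if $m$ is odd, and not at all if $m$ is even. By \eqref{devissage} and the induction hypothesis,
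\[
\mathbf s(\beta^{(n)})\in\Lambda,\qquad\mathbf s(\beta^{(n+1)})\in\pm\mathbf s(\beta_{t_0})+\Lambda .
\]
Moving from $0$ to $1$ and using \eqref{cross} at each zero of $\det\beta_t$, we conclude that $\mathbf s(\beta_t)\in\Lambda$ for all $t\in(0,1]$. Finally, $\mathbf s(b)=\pm\mathbf s(\beta_1)$.
\end{proof}

\subsection{Restriction to compact subgroups}

The analogue of (H4) for $G$ is false: distinct tempered representations in $\mathcal C$ can agree on all compact open subgroups. For example, let $\chi\ne1$ be a unitary unramified character of $F^\times$, and compare the representations $\chi\mathrm{St}_2\times1\times1$ and $\mathrm{St}_2\times\chi\times\chi$ of $GL_4(F)$. We will separate the classes instead. The next lemma is in the spirit of Dat's description of $K_0(G)$ \cite{Dat00}.

Let $d(\pi)$ be the number of composition factors of $r_{\bar P}\pi$ which are unramified twists of $W(M)$-conjugates of $\sigma$. This defines a linear form on $\mathcal R(G)$.

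\begin{lem}\label{compact}
Suppose that $\Theta\in\mathcal R(G)$ restricts to zero on every compact open subgroup. Write $\Theta=\sum\Theta_\fd$ according to \eqref{classes}. Then $d(\Theta_\fd)=0$ for every $\fd$.
\end{lem}

\begin{proof}
Fix $\fd$ and put $\ell(\pi)=d(\pi_\fd)$. This linear form is supported on one Bernstein component. Let $Q$ be any parabolic subgroup, with Levi factor $L$, and let $\rho\in\mathcal R(L)$. We claim that $\ell(i_Q(\rho\otimes\chi))$ is independent of the unramified character $\chi$ of $L$.

We may assume that $\rho$ is a standard module, with data $\tau$ and $z$. Write $\chi=\chi_0\chi_{z'}$ with $\chi_0$ unitary and $z'$ real. In $\mathcal R(G)$ we may induce $(\tau\otimes\chi_0)_{z+z'}$ from a parabolic subgroup for which $z+z'$ is dominant. Induction in stages then writes $i_Q(\rho\otimes\chi)$ as a sum of standard modules, all of the class determined by $\tau$. Also, $d(i_Q(\rho\otimes\chi))$ is independent of $\chi$ by the geometric lemma. This proves the claim.

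By the trace Paley--Wiener theorem \cite{BDK86}, a linear form which is supported on finitely many components and is regular on all such families is a trace. So $\ell(\pi)=\operatorname{tr}\pi(\phi)$ for some $\phi\in C_c^\infty(G)$. Let $\phi_Q\in C_c^\infty(L)$ be its constant term, so that $\operatorname{tr}i_Q(\rho)(\phi)=\operatorname{tr}\rho(\phi_Q)$. By the claim, $(\chi-1)\phi_Q$ has trace zero in every irreducible representation of $L$. By Kazhdan's density theorem \cite{Kaz86}, its regular orbital integrals vanish.

Let $\gamma\in G$ be regular semisimple and contained in no compact subgroup. After conjugation, $\gamma$ is elliptic in some $L$. Its torus is compact modulo the split center of $L$, so $\chi(\gamma)\ne1$ for some unramified character $\chi$ of $L$. Hence the orbital integral of $\phi_Q$ at $\gamma$ vanishes. By descent, so does that of $\phi$.

Every other regular semisimple element lies in a compact open subgroup, and there the character of $\Theta$ vanishes by hypothesis. The Weyl integration formula now gives $\ell(\Theta)=0$.
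\end{proof}

\subsection{Irreducible standard modules}

\begin{thr}\label{standard}
Let $X\in\mathcal D$, and suppose that $\pi=\cF X$ is an irreducible standard module. Then $\pi$ is unitarizable if and only if $X$ is unitary.
\end{thr}

\begin{proof}
As in \eqref{std}, write $X=\Ind D_z$ and $\pi=i_Q(\tau_z)$, with $\tau=\cF^LD$ irreducible and tempered.

Suppose first that $X$ has a positive definite invariant form $b$, and write $\mathbf s(b)=\sum m_T\mathbf s(b_T)$ by Proposition \ref{vogan}. The $W_\sigma$-part of this identity says that
\[
\sum m_T\,T|_{W_\sigma}=X|_{W_\sigma}=(\Ind D)|_{W_\sigma}.
\]
The module $\Ind D$ is tempered, and the form $\Ind b_D$ is positive. By (H4), $m_T$ is the multiplicity of $T$ in $\Ind D$. Therefore $\mathbf s(b)=\mathbf s(\Ind b_D)$. By Proposition \ref{duality}(1), $\cF(\Ind b_D)$ is a definite form on $i_Q\tau$. The representations $i_Q\tau$ and $\pi$ have the same restriction to $K$. Comparing signatures on each $K$-type, we see that $\cF b$ is definite.

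Conversely, suppose that $\pi$ is unitarizable. By Proposition \ref{duality}, its inner product is $\cF b$ for some invariant Hermitian form $b$ on $X$. Again write $\mathbf s(b)=\sum m_T\mathbf s(b_T)$. The $G$-part of this identity says that
\[
\Theta=\pi-\sum m_T\,\epsilon(\cF T)\,\cF T
\]
restricts to zero on every compact open subgroup. By Lemma \ref{sign}, we can choose signs $\epsilon(\fd)$ such that $\epsilon(\cF T)=\epsilon(\fd)$ whenever $\cF T$ has class $\fd$. Since $\pi$ is a standard module, it lies in a single summand $\mathcal R(G)_{\fd_0}$. By Lemmas \ref{compact} and \ref{temp}(1),
\[
0=\sum_\fd\epsilon(\fd)\,d(\Theta_\fd)=[W(M):W_\sigma]\Big(\epsilon(\fd_0)\dim X-\sum m_T\dim T\Big).
\]
The $W_\sigma$-part of the identity gives $\sig b=\sum m_T\dim T$. Hence $\sig b=\pm\dim X$, and $b$ is definite.
\end{proof}

\section{Generic representations}\label{generic}

We now prove the results of the introduction. The first step is to identify the module attached to a generic representation.

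\begin{lem}\label{genmod}
The restriction of $\cG\pi(\sigma,\nu)$ to $\HH^0$ is a direct sum of $R$-conjugates of $X(\nu)$.
\end{lem}

\begin{proof}
Replacing $\nu$ by a $W$-conjugate, we may assume that it lies in the closed chamber of $\bar P'$, with $P'$ adapted. Then $\nu$ is antidominant for $\Phi^+$, and $i_{\bar P'}\sigma_\nu$ is a direct sum of standard modules. A generic irreducible subquotient of a standard module is a subrepresentation \cite[Theorem D]{Sol23}; for the case at hand, see also the proof of \cite[Proposition 2.5]{HO13}. So $\pi(\sigma,\nu)$ embeds in $i_{\bar P'}\sigma_\nu$.

By Frobenius reciprocity and \eqref{weights}, $\nu$ is a weight of $\cG\pi(\sigma,\nu)$. Some irreducible $\HH^0$-summand is therefore a quotient of $\HH^0\otimes_{\C[V]}\C_\nu$. By (H2), it is $X(\nu)$, and Clifford theory finishes the proof.
\end{proof}

\subsection{The generic dual}

\begin{proof}[Proof of Proposition \ref{dual}]
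The group $R$ preserves the dominant chamber. By Lemmas \ref{temp} and \ref{genmod}, $\pi(\sigma,\nu)$ is therefore tempered if and only if $X(\nu)$ is. If $\Phi$ has rank less than $\dim\mathfrak a_M/\mathfrak a_G$, then $x$ and $-x$ are both dominant for some $x\notin\mathfrak a_G^*$, and the condition of Lemma \ref{temp}(3) fails. Otherwise, that condition says that $X(\nu)$ is a discrete series module for the semisimple part of $\HH^0$. Part (1) now follows from (H2).

For (2), we may assume that $Q$ is adapted. Let $Y=\cG(i_Q\tau_z)$. By \eqref{std} and Lemma \ref{genmod} for $L$, the restriction of $Y$ to $\HH^0$ is a direct sum of $R$-conjugates of the standard module $Y^0$ with data $X^L(h/2)$ and $z$. An $\HH$-module is semisimple if and only if its restriction to $\HH^0$ is. Both $Y$ and $Y^0$ have a unique irreducible quotient, of multiplicity one. Hence $Y$ is irreducible if and only if $Y^0$ is.

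Let $e$ be the nilpotent element attached to $X^L(h/2)$. By (H2), $Y^0$ is irreducible if and only if $\operatorname{ad}e:\fg_0\to\fg_1$ is onto. The cokernel is represented by the lowest weight vectors in $\fg_1$ for the $\mathfrak{sl}_2$-triple. Such a vector of $h$-weight $-j$ has $z$-weight $1+j/2$. The space of these vectors has dimension $n_j(1+j/2)-n_{j+2}(1+j/2)$. This proves \eqref{crit}, and also the assertion about $h$ and $z$. Finally, every irreducible generic representation is a standard module with generic tempered data \cite[Corollary 1.2]{HO13}.
\end{proof}

\subsection{The generic unitary dual}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{dual}(2), $\pi(\sigma,\nu)$ is an irreducible standard module. By Theorem \ref{standard}, it is unitarizable if and only if $\cG\pi(\sigma,\nu)$ is unitary. By Lemma \ref{genmod} and \eqref{clifford}, this holds if and only if $X(\nu)$ is unitary. Thus (U1) and (U2) are equivalent.

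The module $X(\nu)$ is a tensor product over the center and the simple factors of $\fg$. The central factor is unitary exactly when the central component of $z$ is zero. For a simple factor, the main theorem of \cite{BC09}, which incorporates \cite{Bar10,Ciu05}, states that $X(h/2+z)$ is unitary if and only if $z\in\mathcal U_0(\mathfrak z(e))$, unless $e$ lies in one of the eight listed orbits. For those orbits, the unitary set is tabulated there.
\end{proof}

\section{Applications}\label{appl}

\subsection{Classical, similitude and general spin groups}

Let $G$ belong to one of the families of \cite{JL24}, and write $\sigma=\tau_1\otimes\dots\otimes\tau_k\otimes\sigma^{(0)}$. In the notation of that paper, put $\tau^\sharp=\omega'_{\sigma^{(0)}}\check\tau$, and let $x_i$ be the exponent of the $i$th factor minus $\beta$. After conjugation, we may assume that $\tau_i\cong\tau_j^\sharp$ implies $\tau_i\cong\tau_j$.

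The rank one reducibility points show that $\Phi$ consists of the following linear forms and their negatives:
\begin{itemize}
\item $x_i-x_j$ if $\tau_i\cong\tau_j$, and $x_i+x_j$ if $\tau_i\cong\tau_j^\sharp$, for $i\neq j$;
\item $x_i$ if $(\tau_i;\sigma^{(0)})$ satisfies (C1), and $2x_i$ if it satisfies (C$\frac12$).
\end{itemize}
A representation $\tau$ occurring $m$ times thus contributes the following factor to $\fg$.
\[
\begin{array}{c|cccc}
\tau&\tau\not\cong\tau^\sharp&(\mathrm C1)&(\mathrm C\frac12)&(\mathrm C0)\text{ or }(\mathrm{CN})\\ \hline
\text{factor}&\mathfrak{gl}_m&\mathfrak{so}_{2m+1}&\mathfrak{sp}_{2m}&\mathfrak{so}_{2m}
\end{array}
\]
With these root systems, Proposition \ref{dual} is the classification of \cite{JL24}, with Jordan blocks in place of segments and \eqref{crit} in place of their conditions (G1)--(G8).

For classical groups, the generic unitary dual is that of \cite{LMT04}. We write out the result for general spin groups, split or not. Let
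\[
\pi=|\cdot|^{x_1}\delta_1\times\dots\times|\cdot|^{x_l}\delta_l\rtimes\sigma^{(t)}
\]
be irreducible and generic, with $\delta_i$ square-integrable, $x_i>0$ and $\sigma^{(t)}$ tempered. Every generic representation with unitary central character has this form. Let $E(\delta)$ be the multiset of those $x_i$ for which $\delta_i\cong\delta$.

Suppose that $\delta\cong\delta^\sharp$ is attached to a segment of length $d$ built on $\tau$. Let $n(\delta)$ be the number of Jordan blocks of size $d$ in the $\tau$-component of the nilpotent element of $\sigma^{(t)}$; here $\mathfrak{so}_1$ has one block of size $1$. Call $\delta$ \emph{orthogonal} if $d$ is even and $\tau$ satisfies (C$\frac12$), or if $d$ is odd and $\tau$ does not.

\begin{cor}
The representation $\pi$ is unitarizable if and only if the following hold for every $\delta$.
\begin{enumerate}
\item If $\delta\not\cong\delta^\sharp$, then $E(\delta)=E(\delta^\sharp)\subset(0,\frac12)$.
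\item If $\delta\cong\delta^\sharp$ is not orthogonal, then $E(\delta)\subset(0,\frac12)$.
\item If $\delta$ is orthogonal, then $(E(\delta),0,\dots,0)\in\mathcal U_0(\mathfrak{so}_{2|E(\delta)|+n(\delta)})$.
\end{enumerate}
\end{cor}

\begin{proof}
By Proposition \ref{dual}(2), $e$ is the nilpotent element of $\delta_1\otimes\dots\otimes\delta_l\otimes\sigma^{(t)}$. Each $\delta_i$ contributes one Jordan block to a factor $\mathfrak{gl}$, or two blocks to a factor $\mathfrak{so}$ or $\mathfrak{sp}$, and $z$ acts on these blocks by $\pm x_i$. Apart from $\mathfrak a_{G,\C}^*$, the centralizer $\mathfrak z(e)$ is a product over the pairs $\{\delta,\delta^\sharp\}$. The factor is general linear in case (1), symplectic in case (2), and the stated orthogonal algebra in case (3).

By \cite{BM96,Bar10}, $\mathcal U_0(\mathfrak{sp}_{2m})$ consists of the parameters with all coordinates in $(-\frac12,\frac12)$. For $\mathfrak{gl}_m$, the multiset of coordinates must in addition be stable under negation. Now apply (U3).
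\end{proof}

\subsection{Principal series}

Let $G$ be split, and let $M=A_0$. A root $\alpha$ is critical exactly when $\sigma\circ\alpha^\vee=1$, and then $a_\alpha=\alpha^\vee$. Let $G_\sigma$ be the split group with maximal torus $A_0$ and with these coroots. We apply Theorem \ref{main} to $G$ and to $G_\sigma$.

\begin{cor}
For every $p$, every unitary character $\sigma$ of $A_0$ and every real $\nu$, the representation $\pi(\sigma,\nu)$ of $G$ is unitarizable if and only if the Iwahori-spherical representation $\pi(1,\nu)$ of $G_\sigma$ is unitarizable.
\end{cor}

Comparisons of this kind are obtained in \cite{BC13} from Roche's types, whose construction excludes small primes. The corollary includes, for instance, all wildly ramified principal series of $E_8(\mathbb Q_2)$.

\end{document}
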